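\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,esint}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\p{\partial}
\def\ep{\varepsilon}
\def\B{\mathcal{B}}
\def\E{\mathcal{E}}
\def\Nb{\mathcal{N}}
\def\Co{\mathcal{C}}
\numberwithin{equation}{section}

\begin{document}

\title{Fractalization of vortex patches and its sharp rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the boundary of a vortex patch can turn from a curve of dimension one into a fractal instantly, and we determine the largest possible rate. For every patch of vorticity $2\pi$, the function $t\mapsto 1/(2-\dim\p\Omega(t))$ is $1$-Lipschitz, for the Hausdorff, packing and upper Minkowski dimensions. The constant $1$ is optimal. We construct countably rectifiable Jordan curves whose Hausdorff dimension is at least $1+(1-\ep)t$ for small $t$, and Jordan curves of finite length whose packing dimension grows equally fast. The upper bound comes from a cancellation in time along particle trajectories. The examples use no symmetry.
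\end{abstract}

\maketitle

\section{Introduction}

\subsection{Vortex patches}

The vorticity of a planar ideal fluid obeys
\begin{equation}\label{eq:euler}
\p_t\omega+u\cdot\nabla\omega=0,\qquad u(x,t)=\frac1{2\pi}\int_{\RR^2}\frac{(x-y)^\perp}{|x-y|^2}\,\omega(y,t)\,dy .
\end{equation}
Yudovich \cite{Yu} proved that a bounded, compactly supported datum has a unique global solution, carried by a flow $\Phi_t$ of area preserving homeomorphisms. If $\omega_0=2\pi\chi_{\Omega_0}$ for a bounded open set $\Omega_0$, then
\[
\omega(t)=2\pi\chi_{\Omega(t)},\qquad \Omega(t)=\Phi_t(\Omega_0),
\]
and $\Omega(t)$ is called a vortex patch. We take the value $2\pi$ as in \cite{KL}; other values only rescale time. No regularity of $\p\Omega_0$ is needed, and a Jordan curve always remains a Jordan curve. This paper concerns the coarsest measure of its regularity, the dimension.

\subsection{Historical development}

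Majda \cite{Ma} suggested that a smooth patch boundary might become nonrectifiable in finite time. Chemin \cite{Ch} ruled this out by showing that $C^{1,\alpha}$ regularity persists forever; see also \cite{BC,Se}. Kiselev and Luo \cite{KL} proved that $W^{2,p}$ regularity persists for $1<p<\infty$, while $C^2$ regularity can be lost instantly. They asked what happens in $C^1$ and in the Lipschitz class. Lee \cite{Le} obtained local wellposedness in certain classes between $C^1$ and $C^{1,\alpha}$. Isolated corners have been studied in detail \cite{EJe}. Acute corners become cusps \cite{EJo}, and right angles can survive on rotating patches \cite{HTZ}.

Much less is known about general rough boundaries. The flow is H\"older continuous with an exponent that decays exponentially in time. Bahouri and Chemin \cite{BaCh} showed that this decay occurs for a vorticity with alternating signs in the four quadrants, a configuration we call a cross. Patches with fractal boundaries appear in the work of Constantin and Wu \cite{CW} on the inviscid limit. Bru\`e and Nguyen \cite{BN} used the exponential integrability of $\nabla u$ to show that the fractional Sobolev index of a Yudovich solution decays no faster than $1/(1+Ct)$, and Jeong \cite{Je} exhibited a gradual loss of $W^{1,p}$ regularity near a cross. However, a flow that is singular only at isolated points cannot change the Hausdorff or packing dimension of any set. To our knowledge the following question has not been answered:
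\begin{center}
\emph{Can the dimension of a patch boundary change in time, and if so, how fast?}
\end{center}
For quasiconformal maps, the corresponding distortion problem was solved by Astala \cite{As}. We answer both parts of the question for the Euler equations.

\subsection{Main results}

We write $\dim_H$, $\dim_P$ and $\dim_M$ for the Hausdorff, packing and upper Minkowski dimensions, so that $\dim_H\le\dim_P\le\dim_M$. The first theorem applies to every patch and to all times.

\begin{theorem}\label{thm:upper}
Let $\dim$ be one of $\dim_H$, $\dim_P$, $\dim_M$, and let $\Omega(t)$ be a vortex patch with $\dim\p\Omega_0<2$. Then $\dim\p\Omega(t)<2$ for all $t$, and
\begin{equation}\label{eq:law}
\left|\frac1{2-\dim\p\Omega(t)}-\frac1{2-\dim\p\Omega(t')}\right|\le|t-t'| .
\end{equation}
In particular, if $\p\Omega_0$ is a curve of finite length, then $\dim_M\p\Omega(t)\le1+\frac{t}{1+t}$ for all $t\ge0$.
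\end{theorem}

\begin{remark}\hfill
\begin{enumerate}
\item The same law holds for any bounded set carried by any compactly supported Yudovich solution, with the right side of \eqref{eq:law} multiplied by $(\sup\omega_0-\inf\omega_0)/2\pi$. See Theorem \ref{thm:general}.
\item For a boundary of finite length, and hence for $C^1$ and Lipschitz patches, it follows that $\chi_{\Omega(t)}\in W^{s,1}$ for all $s<1/(1+t)$.
\item A bound of the form \eqref{eq:law} with some constant can be obtained by the method of \cite{BN}. Combined with Astala's exponential estimate for the Beurling transform \cite{As}, that method gives the constant $\pi/2$. To reach the optimal constant we use the fact that a large strain deforms the vorticity that produces it.
\end{enumerate}
\end{remark}

The next two theorems show that the dimension does change, and that the constant in \eqref{eq:law} cannot be lowered for any of the three dimensions.

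\begin{theorem}\label{thm:hausdorff}
For every $d\in[1,2)$ and $\ep>0$ there are $T>0$ and a Jordan domain $\Omega_0$ with $\dim_H\p\Omega_0=d$ such that
\[
\frac1{2-\dim_H\p\Omega(t)}\ge\frac1{2-d}+(1-\ep)t\qquad\text{for all }t\in[0,T].
\]
The curve $\p\Omega_0$ is the union of countably many line segments and a compact set of zero $d$-dimensional Hausdorff measure.
\end{theorem}

\begin{theorem}\label{thm:length}
For every $\ep>0$ there are $T>0$ and a Jordan domain $\Omega_0$ whose boundary has finite length such that
\[
\dim_P\p\Omega(t)\ge1+(1-\ep)t\qquad\text{for all }t\in[0,T].
\]
\end{theorem}

\begin{remark}\hfill
\begin{enumerate}
\item For $d=1$, the initial curve in Theorem \ref{thm:hausdorff} is polygonal outside a set of zero length. It has Hausdorff dimension greater than one at every time in $(0,T]$.
\item After a reflection and a reversal of time, the same example is a fractal patch boundary that becomes countably rectifiable.
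\item The examples attain the maximal rate only for short times, and we do not prove that $1+t/(1+t)$ is optimal for large $t$. We also do not decide whether the Hausdorff dimension can increase when the initial length is finite.
\end{enumerate}
\end{remark}

\subsection{Outline of the proof}

Two particles at distance $r$ separate at a rate governed by the strain $S_r$ that is induced by the vorticity farther than $r$ from them. A cross occupying the scales between $r$ and $R$ induces the strain $2\log(R/r)$ on a fraction $(r/R)^2$ of its area. Thus it keeps a set of relative area $a$ under the strain $\log(1/a)$. The heart of Theorem \ref{thm:upper} is that, on average in time, no solution does better.

To prove this we follow the time integral of $|S_r|^2$ along a trajectory as $r$ decreases. The contribution of each new range of scales is an exact time derivative. It therefore depends only on the net deformation by the larger scales, however complicated their history. When this deformation is large, the contribution is a double Hilbert transform of the vorticity. We estimate it once in each variable by Zygmund's sharp inequality. Written in terms of entropy, the two estimates telescope when they are added.

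For the lower bounds we place many crosses at each of a sequence of widely separated scales. The cross of \cite{BaCh} is held open by odd symmetry, which a single patch does not have. We replace the symmetry by a fixed-point argument: a small square receives vorticity if, in the flow being constructed, it passes the center of its cross through the first or third quadrant. An invariant convex cone of strains makes this rule consistent over any number of scales. Thin channels then join the squares into one Jordan domain.

\subsection{Organization of the paper}
\begin{enumerate}
\item Section \ref{sec:strain} contains the basic estimates for the strain and the identity behind the cancellation.
\item Section \ref{sec:entropy} proves the entropy inequality.
\item Section \ref{sec:upper} proves Theorem \ref{thm:upper}.
\item Section \ref{sec:cross} constructs the crosses.
\item Section \ref{sec:fractal} iterates the construction and proves Theorems \ref{thm:hausdorff} and \ref{thm:length}.
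\end{enumerate}

\section{The truncated strain}\label{sec:strain}

\subsection{Preliminaries}

We identify $\RR^2$ with $\CC$, write $h=h_1+ih_2$, and put $\omega=2\pi f$. Then
\[
u(z)=i\int\frac{f(w)}{\bar z-\bar w}\,dw .
\]
We call a solution \emph{admissible} if $f_0$ has compact support and takes values in an interval of length one. In particular $|f|\le1$, and $u$ is bounded. The class is preserved by the time reversal $f(t)\mapsto-f(-t)$. If admissible data supported in a fixed disc converge in $L^1$, their flows converge locally uniformly in space and time. This is a standard consequence of uniqueness and the Arzel\`a--Ascoli theorem; see \cite[Chapter 8]{MB} for the underlying theory.

We denote by $|E|$ the area of $E$ and by $\Nb_r(E)$ its open $r$-neighborhood. For a disc or square $B$, we write $cB$ for the concentric dilate. We use the following facts about bounded planar sets \cite{Fa}.
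\begin{itemize}
\item $2-\dim_ME$ is the supremum of all $\kappa$ with $|\Nb_r(E)|=O(r^\kappa)$ as $r\to0$.
\item $\dim_PE$ is the infimum of $\sup_j\dim_ME_j$ over countable decompositions $E=\bigcup E_j$. If $E$ is compact and $\dim_M(E\cap U)\ge d$ for every open $U$ meeting $E$, then $\dim_PE\ge d$.
\item If $E$ carries a probability measure that gives mass $O(s^d)$ to all discs of radius $s$, then $\dim_HE\ge d$.
\end{itemize}

\subsection{Basic estimates}

Define the truncated strain by
\[
S_r(z)=-i\int_{|h|>r}\frac{f(z+h)}{\bar h^2}\,dh .
\]
Where $f$ vanishes near $z$ we write $S=S_0$. There $\p_zu=0$ and $\p_{\bar z}u=S$. The last estimate below is a form of the key lemma of Kiselev and \v Sver\'ak \cite{KS}; see \cite{El} for a version without symmetry.

\begin{lemma}\label{lem:basic}
There is an absolute constant $C_0$ such that every admissible $f$ satisfies
\begin{subequations}
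\begin{align}
&|S_r(z)-S_{r'}(z)|\le2|\log(r/r')|,\qquad |S_r|\le|f|_{L^1}\ \text{ for }r\ge1,\label{eq:a}\\
&|S_r(z)-S_r(z')|\le C_0\qquad\text{if }|z-z'|\le r,\label{eq:b}\\
&|u(z+h)-u(z)-S_{|h|}(z)\,\bar h|\le C_0|h| .\label{eq:c}
\end{align}
\end{subequations}
\end{lemma}

\begin{proof}
If $0\le g\le1$, then $|\int_0^{2\pi}g\,e^{2i\theta}d\theta|\le\int_0^{2\pi}(\cos2\theta)_+d\theta=2$. Adding a constant to $g$ does not change the integral, so \eqref{eq:a} follows in polar coordinates.

In \eqref{eq:b}, the disc $B(z,2r)$ contributes $O(1)$ to each term. Outside it the two kernels differ by $O(r|w-z|^{-3})$.

In \eqref{eq:c}, the disc $B(z,2|h|)$ contributes $O(|h|)$ to each term. Outside it Taylor's formula leaves the kernel $O(|h|^2|w-z|^{-3})$.
\end{proof}

By \eqref{eq:a} and \eqref{eq:c}, the distance $\delta(t)$ between two trajectories satisfies
\begin{equation}\label{eq:loglip}
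\Big|\frac d{dt}\log\delta\Big|\le2\log_+\frac1\delta+|f|_{L^1}+C_0 .
\end{equation}
For small $\delta$ the right side is at most $3\log(1/\delta)$. Hence, if $T\le1/100$ and $\delta(t')$ is small in terms of $|f|_{L^1}$,
\begin{equation}\label{eq:holder}
\delta(t')^{1+4T}\le\delta(t)\le\delta(t')^{1-4T}\qquad\text{for }t,t'\in[0,T].
\end{equation}

\subsection{An identity for linear flows}

Suppose that a strain $A(t)$ moves a vortex, whose position relative to a given particle is $z(t)$. The vortex adds $-i/\bar z^2$ to the strain at the particle. The next lemma shows that the correlation of the two strains depends only on the final deformation. For $s\ge0$ let
\[
k_s(h)=\frac{\sinh(2s)\,h_1h_2}{|h|^2\,(e^{2s}h_1^2+e^{-2s}h_2^2)} .
\]

\begin{lemma}\label{lem:identity}
Let $A:[0,\tau]\to\CC$ be continuous, and let $z(t)=M(t)h$ solve $z'=A\bar z$, $z(0)=h$. There are $\vartheta\in\RR$ and $0\le s\le\int_0^\tau|A|\,dt$ such that for all $h\ne0$,
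\[
\int_0^\tau\re\Big(\bar A\cdot\frac{-i}{\bar z^{2}}\Big)\,dt=k_s(e^{-i\vartheta}h).
\]
\end{lemma}

\begin{proof}
Put $w=M(t)(ih)$. The real linear map $M(t)$ has determinant one, so $\im(\bar zw)=|h|^2$. Therefore
\[
\Big(\frac wz\Big)'=\frac{A(\bar wz-w\bar z)}{z^2}=-2i|h|^2\frac A{z^2}.
\]
The integrand in the lemma is $\re(iA/z^2)$, and $w/z=i$ at $t=0$. So the integral equals $-\re(w/z)(\tau)/(2|h|^2)$.

Write $M(\tau)$ as the rotation by $-\vartheta$, followed by $\operatorname{diag}(e^s,e^{-s})$, followed by another rotation. Since $|z'|=|A||z|$, we have $s\le\int|A|$. The last rotation does not affect $w/z$. When $\vartheta=0$ we may thus take $z=e^sh_1+ie^{-s}h_2$ and $w=-e^sh_2+ie^{-s}h_1$, which gives $k_s(h)$. For general $\vartheta$, replace $h$ by $e^{-i\vartheta}h$.
\end{proof}

\section{An entropy inequality}\label{sec:entropy}

In this section we bound the singular integral with kernel $k_s$ by an entropy, with a constant that is sharp as $s\to\infty$. For integers $m$ let
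\[
\psi_m(y)=\frac1y\,\chi_{\{2^{-m-1}<|y|\le2^{-m}\}},\qquad y\in\RR .
\]

\subsection{The one-dimensional estimate}

We use Zygmund's theorem \cite[Chapter VII, Theorem 2.11]{Zy}: if $g$ is a real function on the circle with $|g|\le1$, then its conjugate function satisfies $\int e^{\alpha|\tilde g|}\le C_\alpha$ for every $\alpha<\pi/2$.

\begin{lemma}\label{lem:1d}
Let $g:\RR\to[-1,1]$, let $m_0<m_1$, and let $\nu$ be a probability measure on a dyadic interval $I$ of length $2^{-m_0}$. For $0<\ep<1$,
\[
\sum_{m_0\le m<m_1}\iint g(x+y)\psi_m(y)\,dy\,d\nu(x)\le2(1+\ep)\sum_{I'}\nu(I')\log\frac{\nu(I')|I|}{|I'|}+C_\ep ,
\]
where $I'$ runs over the dyadic subintervals of $I$ of length $2^{-m_1}$.
\end{lemma}

\begin{proof}
By scaling, assume $I=[0,1)$. Put
\[
F(x)=\int_{2^{-m_1}<|y|\le1}g(x+y)\frac{dy}y,\qquad F_0(x)=P.V.\int_{-2}^3\frac{g(y)}{y-x}\,dy .
\]
For $x\in I'$ we have $F(x)=\fint_{I'}F_0+O(1)$. Indeed, the part of $g$ on $3I'$ contributes $O(1)$ to both sides, by the $L^2$ bound for the Hilbert transform. The transform of the remaining part varies by $O(1)$ on $I'$ and differs by $O(1)$ from its truncation.

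On $I$, the function $F_0$ is $-\pi$ times the conjugate function of the $2\pi$-periodic extension of $g\chi_{[-2,3]}$, up to a bounded error. Hence $\int_Ie^{\alpha F_0}\le C_\ep$ for $\alpha=1/(2+2\ep)$. Let $q$ be the density equal to $\nu(I')/|I'|$ on each $I'$. Jensen's inequality gives
\[
\alpha\int_IF_0\,q\le\int_Iq\log q+\log\int_Ie^{\alpha F_0},
\]
which proves the lemma.
\end{proof}

\subsection{The two-dimensional estimate}

\begin{proposition}\label{prop:entropy}
Let $f$ take values in an interval of length one containing $0$. Let $q$ be a bounded probability density supported in a disc of radius one, and put $\E=3+\int q\log q$. For $s\ge0$, integers $N\ge1$ and $0<\ep<1$,
\begin{multline*}
\int q(x)\int_{2^{-N}<|h|\le1}f(x+h)k_s(h)\,dh\,dx\\
\le\big((1+\ep)s+C_\ep\big)\E+(\ep s+C_\ep)N+C(1+s)^2 .
\end{multline*}
\end{proposition}

\begin{proof}
\noindent{\bf Step 1: reduction to a product kernel.}
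We have
\[
k_s(h)=\frac{w(|h_1/h_2|)}{2h_1h_2},\qquad w(\xi)=\frac{\xi^2}{\xi^2+e^{-4s}}-\frac{\xi^2}{\xi^2+1},
\]
and $\int_0^\infty|w-\chi_{[e^{-2s},1]}|\,d\xi/\xi\le C$. Let $L=\lfloor2s/\log2\rfloor+1$ and
\[
\mathcal I=\{(m,n)\in\ZZ^2:0\le n\le m<N,\ m-n<L\}.
\]
We claim that
\begin{equation}\label{eq:kernel}
\int\Big|k_s(h)\chi_{\{2^{-N}<|h|\le1\}}-\frac12\sum_{\mathcal I}\psi_m(h_1)\psi_n(h_2)\Big|\,dh\le C(N+L^2).
\end{equation}
In the coordinates $(-\log_2|h_1|,-\log_2|h_2|)$, the measure $dh/|h_1h_2|$ is a multiple of Lebesgue measure. Replacing $w$ by the indicator costs $CN$. Replacing $|h|$ by $|h_2|$ in the truncation then costs $CL$. The resulting parallelogram differs from the union of the unit squares indexed by $\mathcal I$ in area at most $C(N+L^2)$. This proves \eqref{eq:kernel}.

It remains to bound $G=\sum_{\mathcal I}G_{m,n}$, where
\[
G_{m,n}=\frac12\iint q(x)f(x+h)\psi_m(h_1)\psi_n(h_2)\,dh\,dx .
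\]

\noindent{\bf Step 2: one row.}
Write $q(R)=\int_Rq$. For $m,n\ge0$ put
\[
H(m,n)=3+\sum_Rq(R)\log\frac{q(R)}{|R|},
\]
where $R$ runs over the dyadic rectangles of size $2^{-m}\times2^{-n}$. By Jensen's inequality, $H$ is nondecreasing in each variable and $H\le\E$. At most nine unit squares carry mass, so $H\ge0$.

Fix $n$. The function $\psi_n$ has mean zero, and its positive part has integral $\log2$. Hence
\[
g_{x_2}(y)=\frac1{\log2}\int f(y,x_2+h_2)\psi_n(h_2)\,dh_2
\]
takes values in $[-1,1]$. The total variation of $\psi_n$ is $O(2^n)$. So for an integer $c\ge1$, moving $x_2$ by at most $2^{-n-c}$ changes $g_{x_2}$ by at most $C2^{-c}$.

On each dyadic rectangle of size $2^{-m_0}\times2^{-n-c}$, freeze $x_2$ and apply Lemma \ref{lem:1d} to the conditional distribution of $x_1$. Averaging over the rectangles gives, for $0<m_1-m_0\le L$,
\begin{multline}\label{eq:row}
\sum_{m_0\le m<m_1}G_{m,n}\le(1+\ep)(\log2)\big[H(m_1,n+c)-H(m_0,n+c)\big]\\+C_\ep+C2^{-c}L .
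\end{multline}
The same holds with the two variables exchanged.

\noindent{\bf Step 3: adding rows and columns.}
Sum $G$ once by rows and once by columns. By \eqref{eq:row} and the monotonicity of $H$,
\[
2G\le(1+\ep)(\log2)(H_1+H_2)+2N(C_\ep+C2^{-c}L),
\]
where, with all sums running from $0$ to $N-1$,
\begin{align*}
H_1&=\sum_nH(n+L,n+c)-\sum_mH\big(m+c,(m-L+1)_+\big),\\
H_2&=\sum_mH(m+c,m+1)-\sum_nH(n,n).
\end{align*}
In $H_1$, the term with index $n$ is at most the subtracted term with index $m=n+L+c-1$. Fewer than $L+c$ indices $n$ have no such partner, so $H_1\le(L+c)\E$. In $H_2$ we pair $m$ with $n=m+c$ and obtain $H_2\le c\E$.

Finally, $L\log2\le2s+1$. Choosing $c=c(\ep)$ large and using \eqref{eq:kernel} completes the proof.
\end{proof}

\section{The upper bound on the dimension}\label{sec:upper}

\subsection{Strain along trajectories}

The following estimate is the main step. As in the method of local entropy averages \cite{HS}, we split the scales into long blocks and add conditional entropies.

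\begin{theorem}\label{thm:strain}
Fix an admissible solution, a time $t_1>0$ and a bounded set $U$. As $r\to0$,
\begin{equation}\label{eq:strain}
\fint_E\fint_0^{t_1}|S_r(t,\Phi_tx)|\,dt\,dx\le\log\frac1{|E|}+o\Big(\log\frac1r\Big),
\end{equation}
uniformly over sets $E\subset U$ of positive area.
\end{theorem}

\begin{proof}
Fix $\ep\in(0,1)$. We will choose a large number $\Lambda$, and then a large integer $N$. By \eqref{eq:a} it suffices to treat $r=2^{-J}$ with $J$ a large multiple of $N$. Constants $C$ may depend on the solution, $t_1$ and $U$. The symbol $o(1)$ refers to $J\to\infty$ with $\ep,\Lambda,N$ fixed, and is uniform in everything else.

Divide $[0,t_1]$ into intervals of equal length $\tau\in[\Lambda/J,2\Lambda/J]$. It is enough to estimate the average over each of them. Shift time so that the interval is $[0,\tau]$, and restart the flow at its left endpoint. The normalized area on $E$ has become a probability measure $\mu$, with density at most $1/|E|$ and with support in a fixed bounded set.

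\noindent{\bf Step 1: the quantity to be propagated.}
Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ be the norm and the real inner product of $L^2([0,\tau],dt/\tau;\CC)$. For $0\le k\le J/N$ put
\[
A_k(t,x)=S_{2^{-kN}}(t,\Phi_tx),\qquad W_k(x)=\big(\|A_k(\cdot,x)\|^2+\ep^2J^2\big)^{1/2}.
\]
By \eqref{eq:a}, $W_0\le\ep J+C$ and $|A_{k+1}-A_k|\le2N$. Concavity of the square root gives
\begin{equation}\label{eq:W}
W_{k+1}-W_k\le\Big\langle\frac{A_k}{W_k},A_{k+1}-A_k\Big\rangle+o(1).
\end{equation}

\noindent{\bf Step 2: linearization on a block of scales.}
By \eqref{eq:loglip}, distances that are initially at least $2^{-J}$ change by at most a factor $e^{C\Lambda}$ during $[0,\tau]$. Let $Q$ be a dyadic square of side $2^{-kN}$, with $k<J/N$. Let $A(t)$ and $W$ be the values of $A_k$ and $W_k$ at its center. For $x\in Q$, \eqref{eq:a} and \eqref{eq:b} give $|A_k(t,x)-A(t)|\le C\Lambda$. Since $W_k\ge\ep J$, it follows that
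\begin{equation}\label{eq:freeze}
\|A_k/W_k-A/W\|=o(1)\qquad\text{on }Q.
\end{equation}

Let $M(t)$, $s$ and $\vartheta$ be associated with $A$ by Lemma \ref{lem:identity}. As $|A|\le CJ$, we have
\begin{equation}\label{eq:s}
|M(t)^{\pm1}|\le e^{C\Lambda},\qquad s\le C\Lambda,\qquad\tau W\ge\max(s,\ep\Lambda).
\end{equation}
For $x\in Q$ and $h$ in the annulus $\mathcal A=\{2^{-(k+1)N}<|h|\le2^{-kN}\}$, put $h(t)=\Phi_t(x+h)-\Phi_t(x)$. By Lemma \ref{lem:basic},
\[
\big|h'(t)-A(t)\overline{h(t)}\big|\le C(\Lambda+N)|h(t)| .
\]
Since $\tau\to0$, Duhamel's formula yields $h(t)=M(t)h+o(1)|h|$.

The image of $\mathcal A$ under $h\mapsto h(t)$ differs from $\mathcal A$ only within two annuli of logarithmic width $C\Lambda$. This map preserves area and transports $f$. Therefore
\[
A_{k+1}(t,x)-A_k(t,x)=-i\int_{\mathcal A}\frac{f(0,x+h)}{\big(\overline{M(t)h}\big)^2}\,dh+O(\Lambda)+o(1).
\]
Insert this in \eqref{eq:W}, and use \eqref{eq:freeze}, the bound $\|A/W\|\le1$ and Lemma \ref{lem:identity}. For $x\in Q$ we obtain
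\begin{equation}\label{eq:block}
W_{k+1}(x)-W_k(x)\le\frac1{\tau W}\int_{\mathcal A}f(0,x+h)\,k_s(e^{-i\vartheta}h)\,dh+C\Lambda+o(1).
\end{equation}

\noindent{\bf Step 3: averaging.}
Suppose $\mu(Q)>0$, and rescale $Q$ to a unit square. Let $q$ be the probability density obtained by averaging the conditional measure $\mu(\cdot\,|Q)$ over the dyadic subsquares of side $2^{-N}$. Its entropy $H_Q=\int q\log q$ lies in $[0,2N]$.

The kernel $k_s$ is smooth away from $0$ and homogeneous of degree $-2$, with bounds depending only on $\Lambda$. As in the proof of \eqref{eq:b}, the integral in \eqref{eq:block} varies by at most $C_\Lambda$ on each subsquare. We apply Proposition \ref{prop:entropy} in rotated coordinates. The conditional mean of that integral is then at most
\[
sH_Q+(3\ep s+C_\ep)N+C_{\ep,\Lambda}.
\]
By \eqref{eq:s} and \eqref{eq:block},
\[
\frac1{\mu(Q)}\int_Q(W_{k+1}-W_k)\,d\mu\le H_Q+\Big(3\ep+\frac{C_\ep}{\ep\Lambda}\Big)N+C_{\ep,\Lambda}+o(1).
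\]
Choose $\Lambda$, then $N$, and then $J$ so large that the right side is at most $H_Q+6\ep N$.

Put $\E_k=\sum_Q\mu(Q)\log(\mu(Q)/|Q|)$, the sum being over the dyadic squares of side $2^{-kN}$. Then
\[
\sum_Q\mu(Q)H_Q=\E_{k+1}-\E_k,\qquad\E_0\ge-C,\qquad\E_{J/N}\le\log\frac1{|E|}.
\]
Summing over $Q$ and $k$ gives
\[
\int W_{J/N}\,d\mu\le\log\frac1{|E|}+7\ep J+C .
\]
Since $\fint_0^\tau|A_{J/N}|\,dt\le W_{J/N}$ and $\ep$ was arbitrary, \eqref{eq:strain} follows.
\end{proof}

\subsection{Distortion of dimension}

As $\p\Omega(t)=\Phi_t(\p\Omega_0)$, the next result contains Theorem \ref{thm:upper}. The division into weakly and strongly stretched particles is in the spirit of \cite{BN}.

\begin{theorem}\label{thm:general}
Let $\Phi_t$ be the flow of an admissible solution, and let $\dim$ be one of $\dim_H$, $\dim_P$, $\dim_M$. If $F$ is bounded and $\dim F<2$, then $t\mapsto1/(2-\dim\Phi_tF)$ is finite and $1$-Lipschitz.
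\end{theorem}

\begin{proof}
Fix $t\in(0,\frac12)$ and $0<\kappa<2-\dim F$. For small $r$ put
\[
\gamma=1+\frac{\kappa t}{1-2t},\qquad\delta=r^\gamma .
\]
We claim that, uniformly over subsets $F'$ of a fixed disc,
\begin{equation}\label{eq:nbhd}
|\Nb_r(F')|\le Cr^\kappa\quad\Longrightarrow\quad|\Nb_\delta(\Phi_tF')|\le r^{\kappa-o(1)} .
\end{equation}
Let $E=\Phi_t^{-1}(\Nb_\delta(\Phi_tF'))\setminus\Nb_r(F')$. For $y\in E$ there is $x\in F'$ such that the distance between the two trajectories falls from at least $r$ to less than $\delta$. Take a time interval on which it passes from $r$ to $\delta$ and stays in $[\delta,r]$. By \eqref{eq:a} and \eqref{eq:c},
\[
\log\frac r\delta\le\int_0^t|S_r(t',\Phi_{t'}y)|\,dt'+t\Big(2\log\frac r\delta+C_0\Big).
\]
So the time average of $|S_r|$ is at least $\kappa\log(1/r)-C_0$ on every trajectory from $E$. Theorem \ref{thm:strain} gives $|E|\le r^{\kappa-o(1)}$. Since $\Phi_t$ preserves area, \eqref{eq:nbhd} follows.

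We deduce that
\begin{equation}\label{eq:codim}
2-\dim\Phi_tF\ge\kappa/\gamma .
\end{equation}
For $\dim_M$, take $F'=F$ in \eqref{eq:nbhd}. For $\dim_P$, apply this to each set of a countable decomposition.

For $\dim_H$, cover $F$ by discs of arbitrarily small radii $r_j$ with $\sum r_j^{2-\kappa}\le1$. For dyadic $r$, let $F_r$ be the union of the discs with $r/2<r_j\le r$. Then $|\Nb_r(F_r)|\le Cr^\kappa$. By \eqref{eq:nbhd}, $\Phi_tF_r$ is covered by $r^{\kappa-o(1)}\delta^{-2}$ discs of radius $2\delta$. For $\kappa'<\kappa/\gamma$, the sum of the $(2-\kappa')$-th powers of all these radii is bounded by a tail of the convergent series $\sum_rr^{\kappa-\gamma\kappa'-o(1)}$. This proves \eqref{eq:codim}.

Letting $\kappa\uparrow2-\dim F$, we find
\[
\frac1{2-\dim\Phi_tF}\le\frac1{2-\dim F}+\frac t{1-2t}.
\]
Apply this on each of $n$ equal parts of any time interval and let $n\to\infty$. This gives one half of the Lipschitz bound, and time reversal gives the other.
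\end{proof}

\section{Crosses without symmetry}\label{sec:cross}

From now on $T\in(0,1/100]$ is fixed and all initial patches lie in $B(0,2)$. Thus \eqref{eq:holder} holds for all distances below an absolute threshold.

\subsection{An invariant cone}

For $0<\phi<\pi/8$ define
\[
m_\phi(a)=\re a\,\sin2\phi-|\im a|\cos2\phi,\qquad\Co_\phi=\{m_\phi\ge0\}=\{|\arg a|\le2\phi\}.
\]
The function $m_\phi$ is $1$-Lipschitz and superadditive, and $\Co_\phi$ is a convex cone. We also put
\begin{gather*}
\ell_+(h)=h_1\cos\phi-|h_2|\sin\phi,\qquad\ell_-(h)=h_2\cos\phi-|h_1|\sin\phi,\\
\Sigma=\{\ell_+>0,\ \ell_->0\}=\{\phi<\arg h<\tfrac\pi2-\phi\},\qquad\Sigma^*=\{\bar h:h\in\Sigma\}.
\end{gather*}
The first lemma describes the motion under a strain in $\Co_\phi$. The second shows that the matching arrangement of vorticity produces a strain in the same cone.

\begin{lemma}\label{lem:cone}
Let $h'=a(t)\bar h$ with $a$ continuous and $a(t)\in\Co_\phi$. If $\ell_+(h(t_0))>0$, then
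\[
\ell_+(h(t))\ge\ell_+(h(t_0))\exp\Big(\cos3\phi\int_{t_0}^t|a|\Big)\qquad\text{for }t\ge t_0 .
\]
If $\ell_-(h(t_0))>0$, then $\ell_-(h(t))\ge\ell_-(h(t_0))$ for $t\le t_0$.
\end{lemma}

\begin{proof}
Suppose $\theta=\arg h\in[0,\frac\pi2-\phi)$. Then $\ell_+(h)=\re(e^{i\phi}h)=|h|\cos(\theta+\phi)$, and
\[
\frac d{dt}\re(e^{i\phi}h)=|a||h|\cos(\phi+\arg a-\theta).
\]
The last angle lies in $[-(\theta+\phi),3\phi]$, so its cosine is at least $\cos3\phi\,\cos(\theta+\phi)$. Negative $\theta$ is symmetric. Thus $\ell_+'\ge|a|\ell_+\cos3\phi$ almost everywhere while $\ell_+>0$, which gives the first claim. For the second, apply the first to $i\overline{h(-t)}$, which solves the same equation with coefficient $\overline{a(-t)}$.
\end{proof}

\begin{lemma}\label{lem:angle}
Let $0\le g\le1$ on the unit circle, with $g=1$ in $\pm\Sigma$ and $g=0$ in $\pm\Sigma^*$. Then $I=-i\int_0^{2\pi}g\,e^{2i\theta}d\theta$ lies in $\Co_\phi$, and $\re I\ge2(2\cos2\phi-1)$.
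\end{lemma}

\begin{proof}
The number $m_\phi(I)$ is the smaller of $\int g\cos(2\theta-2\phi)$ and $-\int g\cos(2\theta+2\phi)$. The weight $\cos(2\theta-2\phi)$ is positive on $(-\phi,\phi)$ and negative on $(\frac\pi2-\phi,\frac\pi2+\phi)$. Hence
\[
\int_{-\phi}^{\pi-\phi}g\cos(2\theta-2\phi)\,d\theta\ge\int_\phi^{\pi/2+\phi}\cos(2\theta-2\phi)\,d\theta=0,
\]
and the same holds on the other half circle. The substitution $\theta\mapsto\frac\pi2-\theta$ handles the second integral. Finally, each half circle contributes at least $\cos2\phi-(1-\cos2\phi)$ to $\re I=\int g\sin2\theta$.
\end{proof}

\subsection{Inserting crosses}

The next definition involves an absolute constant $C_1$, which is fixed in the proof of Proposition \ref{prop:cross}.

\begin{definition}
Let $D\subset B(0,2)$ be measurable and let $V\subset B(0,2)\setminus\overline D$ be compact. For the solution with $f_0=\chi_D$, put $b(t,x)=S(t,\Phi_tx)$. The pair $(D,V)$ is \emph{$\phi$-hyperbolic} if
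\[
\min_{[0,T]\times V}m_\phi(b)>C_1\log\Big(2+\max_{[0,T]\times V}|b|\Big).
\]
\end{definition}

This property passes to compact subsets of $V$. It also survives changes of $D$ of sufficiently small area made at a fixed distance from $V$, because the flow is stable and
\begin{equation}\label{eq:ambient}
b(t,x)=-i\int_D\big(\overline{\Phi_ty-\Phi_tx}\big)^{-2}\,dy .
\end{equation}

Fix $0<\beta<1-50T$ and let $\rho$ be small. Around a point $x$ consider the square annuli
\[
\{y:2^{-k-1}\le|y-x|_\infty\le2^{-k}\},\qquad\rho^{1-10T}\le2^{-k}\le\rho^{\beta+10T}.
\]
Divide the $k$-th annulus into closed squares of side $2^{-k-1}/\lceil\rho^{-20T}\rceil$. We call these the \emph{cells} around $x$. Their boundaries form a connected set of length at most $C\rho^{\beta-10T}$. The closed disc $\overline B(x,\rho)$ is the \emph{core} of $x$. Its double is disjoint from the cells. Let
\begin{equation}\label{eq:lambda}
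\lambda=2(1-\beta-50T)(2\cos2\phi-1)\cos3\phi .
\end{equation}

\begin{proposition}\label{prop:cross}
Let $(D,V)$ be $\phi$-hyperbolic and let $\phi<\phi'<\pi/8$. For all sufficiently small $\rho$ and every $\rho^\beta$-separated set $X\subset V$, there are numbers $\sigma_Q\in[0,1]$, indexed by the cells $Q$ around the points of $X$, with the following properties.
\begin{enumerate}
\item The set $P=\bigcup\sigma_QQ$ has area at most $C\rho^{20T}$.
\item If $V'$ is the union of the cores, then $(D\cup P,V')$ is $\phi'$-hyperbolic.
\item If $y$ and $y'$ lie in the same core and on the same horizontal line, then the flow of $\chi_{D\cup P}$ satisfies
\[
|\Phi_ty-\Phi_ty'|\ge\tfrac12\rho^{-\lambda t}|y-y'|\qquad\text{for all }t\in[0,T].
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Put $r=\rho^{1-20T}$ and $R=\rho^{\beta+20T}$. These will be the inner and outer radii of the crosses. Let $b$ be the strain of the pair $(D,V)$ and let $b_*=\max|b|$. All constants $C$ and $c$ below are absolute.

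\noindent{\bf Step 1: bounds valid for every $\sigma=(\sigma_Q)$.}
There are at most $C\rho^{-2\beta}$ centers, so (1) holds. Let $\Phi$ be the flow of $\chi_{D\cup P}$, and let $x\in X$ and $t\in[0,T]$. For small $\rho$, \eqref{eq:holder} has three consequences.
\begin{enumerate}
\item[(a)] Points of the cells around $x$ stay at distances between $\rho^2$ and $C\rho^{\beta+6T}$ from $\Phi_tx$. Distinct centers stay at least $\rho^{\beta+4T}$ apart.
\item[(b)] Every point whose distance from $\Phi_tx$ lies in $[r,R]$ comes from a cell around $x$.
\item[(c)] If $y,y'$ lie in one cell around $x$, then $|\Phi_ty-\Phi_ty'|\le\rho^{10T}|\Phi_ty-\Phi_tx|$.
\end{enumerate}
For (c), note that $\delta=|y-x|\ge\rho$ and $|y-y'|\le2\rho^{20T}\delta$. The ratio of the two distances at time $t$ is thus at most $2\rho^{20T(1-4T)}\delta^{-8T}\le\rho^{10T}$.

We also need the following.
\begin{enumerate}
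\item[(d)] For $\varrho\le\rho^\beta$, the joint contribution of $D$ and of the cells around the other centers to $S_\varrho(t,\Phi_tx)$ is within $1$ of $b(t,x)$. None of this vorticity comes within distance $R$ of $\Phi_tx$.
\end{enumerate}
Indeed, by (1), \eqref{eq:ambient} and stability, the contribution of $D$ tends to $b$ uniformly as $\rho\to0$. By (a), the other centers contribute at most
\[
C\rho^{2\beta+12T}\sum_{x'\ne x}|\Phi_tx'-\Phi_tx|^{-2}\le C\rho^{4T}\log(1/\rho).
\]

\noindent{\bf Step 2: the fixed point.}
Define
\[
\mathfrak m(\sigma)=\min\big\{m_\phi\big(S_\varrho(t,\Phi_tx)\big):x\in X,\ t\in[0,T],\ \rho^2\le\varrho\le\rho^\beta\big\}.
\]
The flow depends continuously on $\sigma$. Writing $S_\varrho$ as an integral over initial positions and using dominated convergence, we see that $\mathfrak m$ is continuous too. Let $\hat r\in[r,2R]$ be a continuous function of $\mathfrak m(\sigma)$, with
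\[
\hat r=2R\ \text{ if }\mathfrak m\le C_0,\qquad\hat r=r\ \text{ if }\mathfrak m\ge C_0+1 .
\]
Fix a continuous $\zeta:\RR\to[0,1]$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. For a cell $Q$ around $x$ with center $y_Q$, put
\[
h_Q(t)=\Phi_ty_Q-\Phi_tx,\qquad d_Q=\min_{[0,T]}|h_Q|,
\]
and
\[
\Psi_Q(\sigma)=\zeta\Big(\frac{d_Q}{\hat r}\Big)\Big(1-\zeta\Big(\frac{d_Q}R\Big)\Big)\sum_\pm\zeta\Big(\pm\frac{\re h_Q(T)}{\hat r}\Big)\zeta\Big(\pm\frac{\im h_Q(0)}{\hat r}\Big).
\]
At most one term of the sum is nonzero. So $\Psi$ maps a finite-dimensional cube continuously into itself, and Brouwer's theorem gives a fixed point $\sigma$. We use this $\sigma$ from now on.

If $\mathfrak m\le C_0$, then $\hat r=2R$, and the first two factors of $\Psi_Q$ have product zero. Thus $\sigma=0$, and $\mathfrak m\ge\min m_\phi(b)>C_1\log2$. This is a contradiction when $C_1$ is large. Hence $\mathfrak m>C_0$. By \eqref{eq:c} and (a), every $h_Q$ then solves $h_Q'=a_Q(t)\bar h_Q$ with $a_Q(t)\in\Co_\phi$.

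\noindent{\bf Step 3: the scales below $R$.}
Fix $x$ and $t$. We apply Lemma \ref{lem:cone} to $\pm h_Q$, forward and backward from time $t$. Since $h_1\ge\ell_+(h)$ when $\ell_+(h)>0$, and $h_2\ge\ell_-(h)$ when $\ell_-(h)>0$, the definition of $\Psi$ gives the following.
\begin{itemize}
\item If $|h_Q(t)|\le R$, and $\ell_+$ and $\ell_-$ are both at least $2\hat r$ at one of the points $\pm h_Q(t)$, then $\sigma_Q=1$.
\item If $h_Q(t)\in\pm\Sigma^*$, then $\re h_Q(T)$ and $\im h_Q(0)$ have opposite signs, so $\sigma_Q=0$.
\item If $|h_Q(t)|\le\hat r$, then $\sigma_Q=0$.
\end{itemize}
By (c) and (d), $f(t)$ vanishes almost everywhere on $B(\Phi_tx,\hat r/2)$. Now consider the circle of radius $\varrho\in[\hat r,R/2]$ about $\Phi_tx$. By (b) and (c), $f(t)$ satisfies the hypothesis of Lemma \ref{lem:angle} on this circle, except on arcs of total angle $C(\rho^{10T}+\hat r/\varrho)$. This error has a bounded integral with respect to $d\varrho/\varrho$. The radii in $[\hat r/2,\hat r]$ and $[R/2,R]$ also contribute $O(1)$. Therefore, at the point $(t,\Phi_tx)$,
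\begin{align}
m_\phi(S_\varrho-S_R)&\ge-C&&\text{for }\varrho\le R,\label{eq:inner1}\\
\re(S_\varrho-S_R)&\ge2(2\cos2\phi-1)\log(R/\hat r)-C&&\text{for }\varrho\le\hat r/2.\label{eq:inner2}
\end{align}

\noindent{\bf Step 4: the scales above $R$.}
Let $A=\max_t|S_R(t,\Phi_tx)|$, and let $P_x$ be the union of the cells around $x$ with $\sigma_Q>0$. Such cells have $d_Q<2R$. By (c), every particle of $P_x$ comes within $3R$ of $\Phi_tx$ at some time. By \eqref{eq:a} and \eqref{eq:c}, it then spends a time at least $\min(T,c/(1+A))$ in $B(\Phi_tx,6R)$. Fubini's theorem and the preservation of area give
\[
|P_x|\le C(1+A)R^2 .
\]
Splitting the integral at the radius $R\sqrt{2+A}$, we see that $P_x$ contributes at most $C\log(2+A)$ to $S_\varrho$ when $\varrho\ge R$. With (d), this gives
\[
|S_\varrho(t,\Phi_tx)-b(t,x)|\le C\log(2+A)\qquad\text{for }R\le\varrho\le\rho^\beta .
\]
Taking $\varrho=R$ shows that $A\le2b_*+C$. Together with \eqref{eq:inner1}, we obtain
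\[
\mathfrak m\ge\min m_\phi(b)-C\log(2+b_*).
\]
We now fix $C_1$ so large that the right side is at least $C_0+1$. Then $\hat r=r$.

\noindent{\bf Step 5: the cores.}
By \eqref{eq:holder}, the core of $x$ stays in $B(\Phi_tx,r/4)$. On this disc $S=S_{r/4}$, and by \eqref{eq:b} it differs from $S_{r/4}(t,\Phi_tx)$ by at most $C_0$. We have $\mathfrak m>C_0$, so in particular $\re S_R\ge0$. Also $\log(R/r)=(1-\beta-40T)\log(1/\rho)$. For small $\rho$, \eqref{eq:inner2} and \eqref{eq:a} thus show that throughout the disc
\begin{equation}\label{eq:core}
S\in\Co_\phi,\qquad\frac{\lambda}{\cos3\phi}\log\frac1\rho\le\re S\le|S|\le2\log\frac1\rho .
\end{equation}
Since $m_{\phi'}(S)\ge|S|\sin(2\phi'-2\phi)$, property (2) follows for small $\rho$.

For $y,y'$ in the core, $h=\Phi_ty-\Phi_ty'$ solves $h'=a\bar h$, where $a$ is the average of $S$ over the segment joining the two particles. By convexity, $a$ satisfies \eqref{eq:core}. If $h(0)$ is real and positive, then $\ell_+(h(0))\ge\frac12|h(0)|$, and Lemma \ref{lem:cone} gives (3).
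\end{proof}

\section{Fractalization of the boundary}\label{sec:fractal}

Theorems \ref{thm:hausdorff} and \ref{thm:length} come from the same iteration. They differ in the value of $\beta$, in the choice of centers, and in the part of the cores that is kept.

\subsection{The iteration}\label{sec:iteration}

Fix a small $\phi>0$ and angles $\phi_n$ that increase strictly to $\phi$. Define $\lambda$ by \eqref{eq:lambda}. We construct increasing polygonal Jordan domains $D_n$ and finite families $\B_n$ of congruent closed discs, with union $V_n$, such that:
\begin{itemize}
\item the doubles $2B$, $B\in\B_n$, are disjoint, and for $n\ge1$ each lies in a disc of $\B_{n-1}$;
\item each $B\in\B_n$ is disjoint from $\overline{D_n}$, while the interior of $2B$ meets $D_n$;
\item $(D_n,V_n)$ is $\phi_n$-hyperbolic.
\end{itemize}

To start, take the domain $\{z\in(0,1)^2:z_1+z_2>\eta\}$. At time zero its strain at the origin is real, by symmetry, and tends to $+\infty$ as $\eta\to0$. Fix $\eta$ so that this strain satisfies $S\sin2\phi_0>C_1\log(2+S)$. By continuity, the domain and a small disc $B$ about the origin form a $\phi_0$-hyperbolic pair for all sufficiently small $T$. We add a thin spike ending in $2B\setminus B$, call the result $D_0$, and put $\B_0=\{B\}$.

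Suppose stage $n-1$ is complete.

\noindent{\bf Step 1: new crosses.}
Choose a small $\rho_n$ and a $\rho_n^\beta$-separated set $X$ in the union of the discs $\frac12B$, $B\in\B_{n-1}$, meeting each of them. Apply Proposition \ref{prop:cross} with the angles $\phi_{n-1}<\phi_n$, and denote the resulting flow by $\Phi^n$. Choose $\B_n$ inside the cores, with at least one disc in each core. These choices are specified in the next two subsections.

\noindent{\bf Step 2: channels.}
Change the numbers $\sigma_Q$ slightly so that they lie in $(0,1)$. The squares $\sigma_QQ$ and the new discs are then disjoint closed convex sets. Fix $B\in\B_{n-1}$. The point of $\overline{D_{n-1}}$ nearest to the center of $B$ lies outside $B$ and in the interior of $2B$. So there is a connected finite union of segments $Z_B$, in the interior of $2B$, such that:
\begin{itemize}
\item $Z_B$ meets $\overline{D_{n-1}}$, and each of the squares in $B$, in exactly one point;
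\item $Z_B$ avoids the new discs, and meets the interior of the double of each new disc in $B$.
\end{itemize}
After deleting short pieces to break cycles, we may assume that $Z_B$ is a tree. Let $D_n$ be obtained by adding to $D_{n-1}$ a thin polygonal neighborhood of each tree and its squares. This is a Jordan domain. Its perimeter exceeds that of $D_{n-1}$ by at most three times the total length of the trees and of the boundaries of the squares. If the changes in this step have small enough area, then $(D_n,V_n)$ is $\phi_n$-hyperbolic.

\noindent{\bf Step 3: the limit.}
The area of $D_n\setminus D_{n-1}$ can be made as small as we wish. We may therefore arrange, inductively, that for all $m\ge n$ the flow of $D_m$ differs from $\Phi^n$ by less than $\rho_n^3$ on $[0,T]\times B(0,2)$. Put
\[
\Omega_0=\bigcup_nD_n,\qquad K=\bigcap_nV_n,
\]
and let $\Phi$ be the flow of $\Omega_0$. For $y,y'$ on a horizontal line in a core of stage $n$, Proposition \ref{prop:cross} gives
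\begin{equation}\label{eq:stretch}
|\Phi_ty-\Phi_ty'|\ge\tfrac12\rho_n^{-\lambda t}|y-y'|-2\rho_n^3,\qquad t\in[0,T].
\end{equation}

We check that $\Omega_0$ is a Jordan domain. Parametrize $\p D_n$ by $\gamma_n$ so that $\gamma_{n+1}=\gamma_n$ outside disjoint closed arcs $I_B$, $B\in\B_n$, and so that both maps send $I_B$ into $2B$. Since the channels are thin, we may assume $|I_B|\le2^{-n}$. The arcs are nested in the same way as the discs, so $\gamma_n$ converges uniformly to a closed curve $\gamma$.

The parameters that lie in an arc of every stage are mapped bijectively onto $K$. At any other parameter, $\gamma=\gamma_n$ for all large $n$. As $K$ is disjoint from every $\p D_n$, the curve $\gamma$ is injective. It avoids every $D_n$, and a comparison of winding numbers shows that its interior is $\Omega_0$. Thus $\p\Omega_0$ consists of $K$ and countably many segments, and
\[
\Phi_tK\subset\p\Omega(t).
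\]

\subsection{Proof of Theorem \ref{thm:hausdorff}}

Take $\beta=d/2$. As $\phi,T\to0$ we have $\lambda\to2-d$, so we may assume that $\lambda\ge(1-\ep)(2-d)$. In each $B\in\B_{n-1}$, let $X$ consist of the points of $\frac12B$ that belong to the square lattice of spacing $\rho_n^{d/2}$ through the center of $B$. Let $\B_n$ consist of the entire cores. Then
\begin{equation}\label{eq:count}
\#\B_n\asymp|V_{n-1}|\,\rho_n^{-d},\qquad|V_n|\asymp|V_{n-1}|\,\rho_n^{2-d}.
\end{equation}
In particular $\rho_n^d\,\#\B_n\to0$, so $K$ has zero $d$-dimensional measure. We also take $\rho_n$ so small that $|V_{n-1}|\ge\rho_n^{1/n}$.

Let $\mu$ be the probability measure on $K$ that gives equal mass to the discs of each $\B_n$. Fix $t\in[0,T]$, and put
\[
d_t=\frac{d+2\lambda t}{1+\lambda t},\qquad\text{so that}\qquad\frac1{2-d_t}=\frac{1+\lambda t}{2-d}.
\]
We will show that every disc $U$ of radius $s$ satisfies
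\begin{equation}\label{eq:frostman}
\mu(\Phi_t^{-1}U)\le s^{d_t-o(1)}\qquad\text{as }s\to0 .
\end{equation}
This gives $\dim_H\Phi_tK\ge d_t$, including $\dim_HK=d$ at $t=0$, and proves the theorem.

Put $s_n=\rho_n^{\beta(1-5T)}$. By \eqref{eq:holder}, for large $n$ the square of side $\rho_n^\beta$ about a center of stage $n$ has an image of diameter at most $s_n$. These squares have disjoint interiors, and each contains its core. Counting them by area and using \eqref{eq:count}, we get
\begin{equation}\label{eq:mass}
\mu(B\cap\Phi_t^{-1}U)\le C\,\frac{|B\cap\Phi_t^{-1}(2U)|}{|V_n|}\qquad\text{for }B\in\B_n,\ s\ge s_{n+1}.
\end{equation}
Given a small $s$, choose $n$ with $s_{n+1}\le s<s_n$ and write $\rho=\rho_n$. Note that $\rho^{-1/n}\le s^{-3/n}$.

\noindent{\bf Case 1: $s\ge\rho^{\beta+5T}$.}
Enlarge $U$ to radius $s_n$ and sum \eqref{eq:mass} over $\B_{n-1}$. This yields
\[
\mu(\Phi_t^{-1}U)\le Cs_n^2/|V_{n-1}|\le C\rho^{d(1-5T)-1/n}.
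\]
Since $\beta<1$, we have $d(1-5T)\ge(\beta+5T)d_t$ when $T$ is small. So \eqref{eq:frostman} holds.

\noindent{\bf Case 2: $s<\rho^{\beta+5T}$.}
The images of the centers of stage $n$ are $\rho^{\beta+4T}$-separated, and each core stays within $\rho^{1-4T}$ of its center. Hence $U$ meets $\Phi_tB$ for at most one $B\in\B_n$.

Put $w=\rho^{1+\lambda t}$. The set $B\cap\Phi_t^{-1}(2U)$ always has area at most $4\pi s^2$. If $s\ge w$, then by \eqref{eq:stretch} its horizontal sections have length at most $Cs\rho^{\lambda t}$, so its area is at most $Csw$. In both cases, since $1\le d_t<2$,
\[
|B\cap\Phi_t^{-1}(2U)|\le Cs\min(s,w)\le Cs^{d_t}w^{2-d_t}=Cs^{d_t}\rho^{2-d}.
\]
By \eqref{eq:count} and \eqref{eq:mass}, $\mu(\Phi_t^{-1}U)\le Cs^{d_t}\rho^{-1/n}$. This proves \eqref{eq:frostman}.
\qed

\subsection{Proof of Theorem \ref{thm:length}}

Take $\beta=20T$. Now $\lambda\to2$ as $\phi,T\to0$, so we may assume that $\lambda/(2+8T)\ge1-\ep$. At stage $n$, let $X$ consist of the centers of the discs of $\B_{n-1}$, and write $\rho=\rho_n$ and $J=\log(1/\rho)$.

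In each core draw horizontal segments of length $\rho$, centered on the vertical diameter, at all relative heights in $\rho^2J\ZZ\cap[-\rho/2,\rho/2]$. We call them rows. Their total length in one core is comparable to $1/J$. Mark points with spacing $\rho^4$ on each row. Let $\B_n$ consist of discs about the marked points, with a common radius that is at most $\rho^4/10$ and so small that the sum of all the radii is at most $2^{-n}$.

\noindent{\bf Step 1: the initial length is finite.}
For $B\in\B_{n-1}$ we form $Z_B$, before breaking its cycles, from the following pieces:
\begin{itemize}
\item the boundaries of the cells, and a shortest segment from each $\sigma_QQ$ to $\p Q$;
\item a horizontal segment beside each row, passing through the doubles of its discs and missing the discs;
\item a vertical segment to the left of all the discs, joining these horizontal segments to the innermost cells;
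\item the part outside the outermost annulus of a shortest segment from the center of $B$ to $\overline{D_{n-1}}$.
\end{itemize}
The total length, including the perimeters of the squares, is at most
\[
C(\rho^{10T}+1/J)+\operatorname{diam}B .
\]
Taking $\rho_n$ small in terms of $\#\B_{n-1}$, we make the increase of the perimeter at stage $n$ at most $C2^{-n}$. Length is lower semicontinuous under uniform convergence, so $\p\Omega_0$ has finite length.

\noindent{\bf Step 2: the dimension at time $t$.}
Put $w=\rho^{2+8T}$ and fix a core of stage $n$. By \eqref{eq:holder}, marked points on different rows have images at least $w$ apart. On each row select marked points with consecutive distances between $4w\rho^{\lambda t}$ and $5w\rho^{\lambda t}$. By \eqref{eq:stretch}, their images are also at least $w$ apart.

Each disc of $\B_n$ contains a point of $K$, and its image has diameter at most $\rho^3$. Hence the image of the part of $K$ in this core contains at least
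\[
\frac c{J\,w\,\rho^{\lambda t}}=w^{-1-\lambda t/(2+8T)+o(1)}
\]
points that are $w/2$-separated.

Every open set that meets $\Phi_tK$ contains the image of a core of every sufficiently late stage. Its intersection with $\Phi_tK$ therefore has upper Minkowski dimension at least $1+\lambda t/(2+8T)$. Since $\Phi_tK$ is compact,
\[
\dim_P\p\Omega(t)\ge\dim_P\Phi_tK\ge1+(1-\ep)t ,
\]
as claimed.
\qed

\end{document}
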